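# Every density is an equilibrium for K-exclusion, and percolation limit shapes have no vertices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the totally asymmetric $K$-exclusion process has a shift-ergodic stationary law at every density and that its flux is strictly concave. The same holds when particles jump in batches. A variational formula and the Gobron–Saada discrepancy inequality reduce both statements to the absence of corners in a shape function. Our argument against corners works in every dimension. It shows that the first-passage limit shape on $\mathbb Z^d$ is never a polytope for continuous i.i.d. weights with finite moments of all orders.

## 1. Introduction

Gobron and Saada [GS] couple conservative systems in which several particles jump at once. They match jump sizes through the tail sums of the rates, and they show that discrepancies between the two copies never increase. It follows that the extremal shift-invariant stationary laws form an ordered family, indexed by a closed set $\mathcal R$ of densities.

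They do not ask whether $\mathcal R$ is the whole interval. A gap would mean that a homogeneous initial state separates into two phases. The standard test case is $K$-exclusion, in which each site holds at most $K$ particles.

### Previous results

For $K=1$ the Bernoulli measures are stationary [Li]. For $K\ge2$ the stationary laws are not explicit. Seppäläinen [S1] proved a hydrodynamic limit with a concave flux. The existence of shift-ergodic stationary laws at all densities remained open [S2]. Bahadoran, Guiol, Ravishankar and Saada [BGRS, Proposition 3.1] proved that $\mathcal R$ is closed and contains $0$ and $K$, and they interpolate the flux linearly across any gaps.

For first-passage percolation, Damron and Hochman [DH] and Auffinger and Damron [AD] found planar weight laws whose limit shapes are not polygons. In 2026, OpenAI [OAI] proved that the planar shape is differentiable for Gamma weights and strictly convex for exponential weights. Janjigian, Rassoul-Agha and Seppäläinen [JRS] then proved differentiability for the planar corner growth model with general weights. A further improvement of [OAI], which I have not seen, is mentioned in [Geo].

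The theorems of [OAI] and [JRS] are planar, and $K$-exclusion with $K\ge2$ is neither of their models. In sufficiently high dimension, Auffinger and Tang [AT] excluded particular polytopes, namely the cube and the cross-polytope. I know of no result excluding all polytopes for $d\ge3$, even for exponential weights.

### New results

Fix an integer $K\ge1$ and rates $r_1,\dots,r_K\ge0$ with $r=\sum_m r_m>0$. In *batch $K$-exclusion* on $\{0,\dots,K\}^{\mathbb Z}$, each bond $(x,x+1)$ receives Poisson marks of size $m$ at rate $r_m$. At such a mark,
$$\min\{m,\ \eta(x),\ K-\eta(x+1)\}$$
particles move from $x$ to $x+1$. Ordinary $K$-exclusion is the case $r_1=r=1$.

**Theorem 1.** For batch $K$-exclusion the following hold.

1. For every $\rho\in[0,K]$ there is exactly one shift-ergodic stationary law $\mu_\rho$ of density $\rho$. Thus $\mathcal R=[0,K]$.
2. From any shift-ergodic initial law of density $\rho$, the process converges in law to $\mu_\rho$.
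3. The mean current under $\mu_\rho$ is a strictly concave function of $\rho\in[0,K]$.

**Theorem 2.** Let $d\ge2$, and let the weights be i.i.d. with finite moments of all orders.

1. Consider first-passage percolation on $\mathbb Z^d$ with edge weights $\tau\ge0$ such that $P(\tau=\operatorname{ess\,inf}\tau)<p_c(\mathbb Z^d)$. The limit shape has no vertex: its normal cone at every boundary point has dimension at most $d-1$. In particular, it has uncountably many extreme points and is not a polytope.
2. Consider directed last-passage percolation on $\mathbb Z^d$ with vertex weights that have no atom at their essential supremum. At every point of $(0,\infty)^d$, the superdifferential of the shape function has dimension at most $d-2$.

The new statements are Theorem 1 for $K\ge2$ and Theorem 2 for $d\ge3$. For $d=2$, Theorem 2 is differentiability, and I claim no priority for it. For $d\ge3$ it does not exclude edges. Theorem 1 does not cover every attractive system of [GS].

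### Method and credit

The Poisson marks give a single path metric that governs all initial states at once, extending the variational formula of [S1] to batches. Sharing the marks realizes the coupling of [GS], whose discrepancy inequality then gives uniqueness, convergence and ergodicity. The use of strict concavity to rule out mixtures parallels the queueing argument of [MP].

Both theorems rest on Theorem 3 below. Three devices in its proof appear in [OAI]: independent parallel trials against an extreme supporting functional, a characteristic length for each width, and a perturbation of the weights that bounds this length. In place of the nested grids and BK counting of [OAI], we define the characteristic length by an expectation, bound it polynomially on both sides, and compare three widths. This comparison does not use planarity. Lemma 6 also draws on ideas of Alexander [Al] and of Wehr and Aizenman [WA].

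## 2. Path models

Write $[z]$ for a lattice point nearest to $z$. A *path model* in dimension $d\ge2$ has the following ingredients, all covariant under lattice translations.

- There is a set $V$ with $\mathbb Z^d\subset V\subset\mathbb R^d$, and a deterministic set of directed *steps* of length at most 1 between points of $V$. Every non-lattice point has a step from a lattice point and a step to a lattice point.
- There are i.i.d. variables $(\omega_y)_{y\in\mathbb Z^d}$, called *cells*. Each step is attached to one cell within distance 2 of its endpoints.
- The cost of a step is the sum of a bounded nonnegative deterministic term and a random term. The random term is a function of the attached cell.

A path $\gamma$ is a finite, possibly empty, chain of steps. Costs add along it, and its displacement is $\Delta\gamma$. Let $T(p,q)$ be the least cost of a path from $p$ to $q$, and let $T_n(p,q)$ be the least cost using at most $n$ steps. Where an infimum is not attained, arbitrarily good near-minimizers serve in place of minimizers.

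**(H1)** Closed paths have nonnegative cost. There are variables $b_y=b(\omega_y)$, with all moments finite, such that along any self-avoiding path the random terms attached to $y$ have total absolute value at most $b_y$.

**(H2)** There are a convex, positively homogeneous function $g:\mathbb R^d\to(-\infty,\infty]$, an open cone $\mathcal C\not\ni0$ on which $g$ is finite, and a constant $\Lambda$, such that:

- $ET(0,z)\ge g(z)$ for all $z\in\mathbb Z^d$;
- every $z\in\mathcal C\cap\mathbb Z^d$ can be reached from $0$ in at most $\Lambda|z|$ steps;
- $n^{-1}ET_{\Lambda n|v|}(0,[nv])\to g(v)$ for every $v\in\mathcal C$.

The last hypothesis concerns one direction $\xi\in\mathcal C$ and excludes deterministic models. Put $z_s=[s\xi]$.

**(H3)** There are constants $c>0$, $C$ and $C_p$ such that the following holds for all large $s$. Let $Q$ be a bounded set containing a path from $0$ to $z_s$. Let $X$ be the least cost of such a path in $Q$, and let $N$ be the number of cells within distance 2 of $Q$. Then some random variable $D$ satisfies $\|D\|_p\le C_p$ for all $p<\infty$ and
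$$\operatorname{Cov}(X,D)\ge \frac{cs}{\sqrt N}-\bigl(EX-sg(\xi)\bigr)-C .$$

Let $\partial g(\xi)$ be the set of linear functionals $\ell\le g$ with $\ell(\xi)=g(\xi)$. It is nonempty, compact and convex, and has dimension at most $d-1$.

**Theorem 3.** If (H1) and (H2) hold, and (H3) holds at $\xi$, then $\dim\partial g(\xi)\le d-2$.

## 3. Proof of Theorem 3

Suppose that $\dim\partial g(\xi)=d-1$. Then sideways motion has a linear price in the limit. We show that this price is also paid at finite scales. A long cheap path must therefore stay in narrow tubes for long stretches, and we show that this too is expensive.

### 3.1 Normalization

Choose $\ell_0$ in the relative interior of $\partial g(\xi)$. The *excess* of a path is
$$W(\gamma)=\operatorname{cost}(\gamma)-\ell_0(\Delta\gamma).$$
In this section $T$ and $T_n$ refer to $W$, and $g$ is replaced by $g-\ell_0$.

Write $z=x(z)+t(z)\xi$ with $x(z)\perp\xi$. After multiplying all costs by a constant, $\partial g(\xi)$ contains $z\mapsto2\zeta\cdot z$ for every unit vector $\zeta\perp\xi$. Hence
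$$g(\xi)=0,\qquad g(z)\ge2|x(z)|. \tag{1}$$
Lengthen $\xi$ so that $|\xi|\ge1$ and $\xi+x\in\mathcal C$ whenever $|x|\le1$. Each step then changes $t$ by at most 1. By convexity there is $L\ge2$ such that
$$g(z)\le L|x(z)|\quad\text{when }|x(z)|\le t(z). \tag{2}$$
In particular, $|\ell(z)|\le L|x(z)|$ for every $\ell\in\partial g(\xi)$.

For a unit vector $\zeta\perp\xi$, let $\ell_\zeta$ maximize $\ell(\zeta)$ over $\partial g(\xi)$. The maximum is the one-sided derivative of $g$ at $\xi$ in direction $\zeta$, so
$$(g-\ell_\zeta)(A\xi+\zeta)\downarrow0\quad\text{as }A\to\infty. \tag{3}$$
Since $\ell_\zeta(\zeta)\ge2$, compactness gives a finite set $\mathcal Z$ of such unit vectors with
$$\max_{\zeta\in\mathcal Z}\ell_\zeta(z)\ge|x(z)|\quad\text{for all }z. \tag{4}$$

Below, $w$ is a large integer. An event holds *with overwhelming probability* (w.o.p.) if its complement has probability $O(w^{-k})$ for every $k$.

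In a ball of radius polynomial in $w$, (H1) gives $\|\max_yb_y\|_p=O(w^\varepsilon)$ for all $p$ and $\varepsilon>0$. By loop erasure, the excess of every path in this ball is bounded below by one variable with polynomially bounded moments. A similar upper bound holds for paths with polynomially many steps. By Cauchy–Schwarz, the failure of a w.o.p. event therefore contributes $o(1)$ to each expectation below.

### 3.2 Two standard estimates

**Lemma 4 (connections).** Fix a compact set $\mathcal K\subset\mathcal C$ and $\varepsilon,k>0$. For large $w$, any $p,q\in V$ with $q-p\in w\mathcal K$ are joined by a path of $O(w)$ steps that lies within $\varepsilon w$ of the segment $[p,q]$ and is determined by the cells there. Call this path a *connection*. W.o.p., all connections with $|p|\le w^k$ satisfy $W\le g(q-p)+\varepsilon w$.

*Proof.* One step at each end reduces the claim to lattice endpoints. By a union bound and translation invariance, it suffices to treat $p=0$ and one $q$, with uniform estimates. By compactness we may assume $|q/w-v|\le\delta^2$, where $v\in\mathcal K$ is fixed and $\delta=\delta(v,\varepsilon)$ is small.

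By (H2), choose $n$ so that $z=[nv]$ satisfies
$$|z/n-v|\le\delta^2,\qquad ET_{\Lambda n|v|}(0,z)\le n(g(v)+\delta).$$
For $0\le i<j=\lfloor(1-\delta)w/n\rfloor$, join $iz$ to $(i+1)z$ by the best path of at most $\Lambda n|v|$ steps. These excesses are identically distributed and finitely dependent, and have all moments. Their sum is therefore at most $wg(v)+O(\delta w)$ w.o.p.

The remainder $q-jz=\delta w(v+O(\delta))$ lies in $\mathcal C$. Cover it by a fixed self-avoiding path of $O(\delta w)$ steps. By (H1) its excess is $O(\delta w)$ w.o.p. The whole path lies within $O(\delta w)$ of the segment, and $g$ is continuous at $v$. ∎

**Lemma 5 (concentration).** Consider polynomially many (in $n$) variables
$$U_i=\inf_\gamma\{W(\gamma)+F_i(\Delta\gamma)\}.$$
Here $F_i$ is deterministic and continuous. The path $\gamma$ has at most $n$ steps, starts in a prescribed subset of a unit cube, and ends in a prescribed set. Assume each of these families of paths is nonempty. Then
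$$E\min_iU_i\ge\min_iEU_i-o(n^{2/3}),$$
uniformly in the functions $F_i$.

*Proof.* Let $U$ be one of the variables, and let $U^y$ be its value after resampling $\omega_y$. For $p\ge2$, [BBLM, Theorem 2] states that
$$\|(EU-U)^+\|_p\le C\sqrt{p\,\|\mathcal V\|_{p/2}},\qquad \mathcal V=\sum_yE\bigl[((U^y-U)^+)^2\mid\omega\bigr].$$
Take a self-avoiding minimizer. Resampling can raise $U$ only if $y$ is one of its at most $n$ cells, and then by at most $b_y+b_y'$, where $b_y'$ is the resampled value. Hence $\mathcal V\le2n(\max_yb_y^2+Eb_0^2)$, with the maximum over $O(n^d)$ cells. So $\|(EU-U)^+\|_p=O(n^{3/5})$ for every $p$. Taking $p$ large gives $E\max_i(EU_i-U_i)^+=o(n^{2/3})$. ∎

### 3.3 The characteristic length

For integers $s\ge w$ put
$$Q(w,s)=\{|x|\le w,\ -w\le t\le s+w\}.$$
Let $X(w,s)$ be the least excess of a path from $0$ to $z_s$ in $Q(w,s)$. A chain of connections gives such a path with $O(s)$ steps. Define
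$$\Theta(w)=\min\{s\ge w:\ EX(w,s)>w\}.$$

**Lemma 6.** For all large $w$, we have $w^{5/4}\le\Theta(w)\le w^{d+2}$.

*Proof of the upper bound.* Let $s=w^{d+2}$ and $X=X(w,s)$, and suppose that $EX\le w$. In (H3) we have $N=O(w^{d-1}s)$, so $\operatorname{Cov}(X,D)\ge c'w^{3/2}$. Since $|D|\le w^{1/4}$ w.o.p., it follows that $E|X-EX|\ge c''w^{5/4}$.

Let $X'$ be the translate of $X$ by $[3w\zeta]$, for some unit vector $\zeta\perp\xi$. It is independent of $X$, so
$$E\min(X,X')=EX-\tfrac12E|X-X'|\le w-\tfrac12c''w^{5/4}.$$
Connect $[-4w\xi]$ to the start of the cheaper of the two paths, and connect its end to $z_{s+4w}$. By Lemma 4 this adds $O(w)$ to the mean excess. Thus $ET([-4w\xi],z_{s+4w})<0$, which contradicts $ET\ge g\ge0$.

*Proof of the lower bound.* For $\theta>0$ let
$$u_n=E\inf_\gamma\{W(\gamma)-|x(\Delta\gamma)|-\theta\,t(\Delta\gamma)\},$$
where $\gamma$ starts in $[0,1)^d$ and has at most $n$ steps. Split a path of at most $2n$ steps into two paths of at most $n$ steps. The second starts in one of $O(n^d)$ unit cubes. The triangle inequality and Lemma 5 give $u_{2n}\ge2u_n-n^{2/3}$ for large $n$, uniformly in $\theta$. Iterating, and then applying (H2) with $v=\xi$, gives
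$$\frac{u_n}{n}\le\limsup_{j\to\infty}\frac{u_j}{j}+3n^{-1/3}\le-\frac{\theta}{\Lambda|\xi|}+3n^{-1/3}.$$

Take $\theta=5\Lambda|\xi|n^{-1/3}$, so that $u_n\le-2n^{2/3}$. Extend each path to lattice endpoints, at mean cost $o(n^{2/3})$, and apply Lemma 5 to the possible pairs of endpoints. We obtain a deterministic $z\in\mathbb Z^d$, with $|z|\le n+2$, such that $F=ET_{n+2}(0,z)$ satisfies
$$F-|x(z)|-\theta t(z)\le-n^{2/3}.$$
By (1), $F\ge2|x(z)|$. Hence $F/2+n^{2/3}\le\theta t(z)=O(n^{2/3})$, and therefore
$$t(z)\ge c'n,\qquad |x(z)|\le F=O(n^{2/3}).$$

Now take $n=\lfloor w^{9/10}\rfloor$ and $w\le s\le w^{5/4}$. Concatenate $\lfloor(s-w)/t(z)\rfloor$ successive optimal paths of displacement $z$, each with at most $n+2$ steps. The mean excess and the sideways drift are both $O(sn^{-1/3})=o(w)$, and each piece has diameter $o(w)$. The remaining displacement to $z_s$ is $w\xi+o(w)$, and we cover it by a connection with $\varepsilon=1/2$. The resulting path lies in $Q(w,s)$ and has mean excess less than $w$. ∎

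### 3.4 Sideways motion is expensive

**Lemma 7.** There is a constant $C_1$ with the following property. Fix any $R\ge1$, and put
$$\mathcal B=\{|x|\le Rw,\ |t|\le R\Theta(w)\},\qquad Y^*=\sup_{\gamma\subset\mathcal B}\bigl(|x(\Delta\gamma)|-W(\gamma)\bigr).$$
Then $E(Y^*-C_1w)^+=o(w)$.

It is essential that $C_1$ does not depend on $R$.

*Proof.* Fix $\zeta\in\mathcal Z$. Write $\ell=\ell_\zeta$, $g_\ell=g-\ell\ge0$ and $W_\ell(\gamma)=W(\gamma)-\ell(\Delta\gamma)$. Let $Y$ be the supremum of $-W_\ell$ over paths in $3\mathcal B$ that start in
$$\mathcal S=\{|x|\le w,\ 0\le t\le\Theta(w)/2\}.$$
The empty path gives $Y\ge0$. The set $\mathcal B$ is covered by boundedly many lattice translates $o+\mathcal S$, each with $\mathcal B\subset o+3\mathcal B$. By (4), it suffices to show that $E(Y-C_1w)^+=o(w)$.

*Step 1: parallel trials.* Fix an integer $B$ and put $S=7R$. Choose $A$ so large that
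$$g_\ell(A\xi+a\zeta+x)\le5L\qquad\text{for }0\le a\le(B+1)S,\ x\perp\xi,\ |x|\le2, \tag{5}$$
and that all these vectors lie in $\mathcal C$. This is possible because $g_\ell$ is subadditive, $g_\ell(2\xi+x)\le4L$ by (2), and $g_\ell((A-2)\xi+a\zeta)\to0$ uniformly in $a$ by (3).

For $1\le i\le B$, let $Y_i$ be the translate of $Y$ by $[iSw\zeta+(A+2)w\xi]$. The $Y_i$ depend on disjoint sets of cells, and none of these cells is within distance 2 of the tube $\{|x|\le w\}$. Let $G=\max_iY_i$. Let $\gamma^*$ be a path realizing $G$, with endpoints $p$ and $q$.

*Step 2: one stage.* Put $s=\lfloor t(p)-Aw\rfloor$. By Lemma 6, $w\le s<\Theta(w)$. A *stage* is the concatenation of four paths:

1. the minimizer of $X(w,s)$;
2. a connection from $z_s$ to $p$;
3. the path $\gamma^*$;
4. a connection from $q$ to $Z=[q+w(A\xi+(B+1)S\zeta)]$.

Since $s$ is independent of the cells near the tube, the first piece has $EW_\ell\le w+O(1)$. By Lemma 6 all endpoints lie in a ball of polynomial radius, so Lemma 4 applies to them even though they are random. Taking $\varepsilon=1/4$ and using (5), we get
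$$EW_\ell(\text{stage})\le(10L+2)w-EG. \tag{6}$$

*Step 3: repeating the stage.* Keep $w$ fixed and large. Start a translated stage at $Z$, another at its endpoint, and so on. Let $Z_k$ be the endpoint after $k$ stages.

A stage started at $0$ depends only on cells with $y\cdot\zeta\ge-2w$. Its endpoint is determined by cells with $y\cdot\zeta\le(BS+4R)w$, and it satisfies $Z\cdot\zeta\ge(BS+10R)w$. By induction, the event $\{Z_k=z\}$ depends only on cells with $y\cdot\zeta\le z\cdot\zeta-6Rw$. It is therefore independent of the stage started at $z$. So $W_\ell$ has the same mean on every stage.

By monotone convergence, we may restrict pieces 1 and 3 to a large fixed number of steps, at the price of adding 1 to the right side of (6). Then $k$ stages have at most $n=O(k)$ steps. Lemma 5 and $ET\ge g\ge\ell$ give
$$k\,EW_\ell(\text{stage})\ge E\min_{z\in\mathbb Z^d}\{T_n(0,z)-\ell(z)\}\ge-n^{2/3}.$$
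Divide by $k$ and let $k\to\infty$. This yields $EG\le C_0w$ for all large $w$, where $C_0=10L+3$ depends on neither $B$ nor $R$.

*Step 4: from the maximum to one trial.* Put $C_1=2C_0$. Markov's inequality gives $P(G\le C_1w)\ge1/2$. Also
$$G\ge\sum_{i=1}^B(Y_i-C_1w)^+\,\mathbf 1\{Y_j\le C_1w\text{ for all }j\ne i\},$$
because at most one term is nonzero. By independence, $E(Y-C_1w)^+\le C_1w/B$ for large $w$. Since $B$ is arbitrary, the lemma follows. ∎

### 3.5 Three widths

Fix the constants
$$B=20(d+3),\qquad \beta=\frac1{10L(7B+4)}.$$
Let $M$ be a large integer, chosen in terms of $d$, $\beta$ and $C_1$ only.

There are arbitrarily large $w=M^j$ such that
$$\Theta(w)\le M^{d+3}\,\Theta(w/M),\qquad \Theta(Mw)\ge M^{6/5}\,\Theta(w). \tag{7}$$
To see this, put $a_j=\Theta(M^{j+1})/\Theta(M^j)$. By Lemma 6, each of the inequalities $a_j\le M^{d+3}$ and $a_j\ge M^{6/5}$ holds infinitely often. Take a large $i$ satisfying the first, and the least $j>i$ satisfying the second. Then $a_{j-1}\le M^{d+3}$, which gives (7).

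From now on $w\to\infty$ through such values, with $M$ fixed. Put
$$v=w/M,\qquad u=\beta w,\qquad H=\Theta(w).$$
A *block* is a lattice translate of $\{|x|\le3u,\ w\le t\le H-w\}$. A *crossing* is a path in the block from $\{t\le2w\}$ to $\{t\ge H-2w\}$, with these sets translated in the same way. A block is *expensive* if every crossing has $W>w/4$. Let $\pi$ be the probability of this event.

**Lemma 8.** For all large $w$ satisfying (7), we have $\pi\ge M^{-1/20}$.

*Proof.* Consider the blocks translated by $[7iu\zeta]$ for $1\le i\le B$, where $\zeta\perp\xi$ is a unit vector. They are independent and lie in $\{|x|\le w/(10L)\}$.

We also build a reserve path. By (7) and Lemma 6, $H-2w$ is a sum of at most $3M^{d+3}$ integers $s_j\in[v,\Theta(v))$. Starting at $z_w$, concatenate minimizers for the corresponding translates of $X(v,s_j)$. This path stays in $\{|x|\le2v\}$ and ends within $O(1)$ of $z_{H-w}$. Its mean excess is at most $3M^{d+3}v$. For $M\ge2/\beta$ it is independent of the $B$ blocks.

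If one of the blocks is not expensive, take a crossing of it with $W\le w/4$. Otherwise take the reserve path. Connect $0$ to the start of the chosen path, and connect its end to $z_H$. By (2) and Lemma 4 with $\varepsilon=1/50$, the two connections have total mean excess at most $w/4$. The whole path lies in $Q(w,H)$. By the definition of $H$,
$$w<EX(w,H)\le\frac w4+\frac w4+3\pi^BM^{d+2}w .$$
For $M\ge6$ this gives $\pi^B\ge M^{-(d+3)}$. ∎

*Completion of the proof of Theorem 3.* Put
$$k=\lceil M^{1/10}\rceil,\qquad J=\lfloor M^{11/10}/4\rfloor,\qquad s=(Jk+1)H.$$
By (7) and Lemma 6, $Mw\le s<\Theta(Mw)$. Hence
$$EX(Mw,s)\le Mw. \tag{8}$$

Apply Lemma 7 at width $v$ with $R=M^{d+5}$. By (7), its box contains $Q(Mw,s)$. So every path in $Q(Mw,s)$ satisfies
$$W(\gamma)\ge|x(\Delta\gamma)|-Y^*, \tag{9}$$
and for large $w$ we have $EY^*\le2C_1v$ and $P(Y^*>2C_1v)\le1/4$.

Choose a $u/2$-net of $\{x\perp\xi:|x|\le Mw\}$ with at most $CM^{d-1}$ points, where $C=C(d,\beta)$. For a net point $a$ and $1\le j\le J$, the *stack* $(a,j)$ consists of the $k$ blocks translated by $[a+iH\xi]$, with $(j-1)k\le i<jk$. The blocks in a stack are independent. By Lemma 8, the probability that some stack has no expensive block is at most
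$$CM^{d+1}\exp(-M^{1/20})\le\tfrac14$$
when $M$ is large.

So with probability at least $1/2$, every stack has an expensive block and $Y^*\le2C_1v$. On this event, take any path from $0$ to $z_s$ in $Q(Mw,s)$. For $1\le j\le J$, let $\gamma_j$ be its portion between the first visits to $\{t\ge(j-1)kH\}$ and to $\{t\ge jkH\}$. There are two cases.

- If $\gamma_j$ reaches sideways distance $u$ from its start, then by (9) it contains a subpath with $W\ge u-Y^*$.
- Otherwise it stays within sideways distance $2u$ of some net point $a$. It then contains a crossing of every block of the stack $(a,j)$, and hence a subpath with $W>w/4\ge u$.

We obtain $J$ non-overlapping subpaths, each with $W\ge u-Y^*$. By (9), each of the $J+1$ remaining pieces has $W\ge-Y^*$. If $M\ge12C_1/\beta$, then on this event
$$X(Mw,s)\ge J(u-6C_1v)\ge Ju/2 .$$
Off the event, $X(Mw,s)\ge-Y^*$. Together with (8), this gives
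$$M\ge\frac{\beta J}{4}-\frac{2C_1}{M}.$$
Since $J$ grows like $M^{11/10}$, this is false for large $M$. ∎

## 4. Proof of Theorem 1

In this section $(x,t)$ denotes ordinary space and time.

### 4.1 The coupling

When a bond has occupation numbers $(\alpha,\beta)$, the rate of moving more than $k$ particles is
$$\Sigma^k_{\alpha,\beta}=\mathbf 1\{k<\alpha\wedge(K-\beta)\}\sum_{m>k}r_m .$$
The coupling of [GS] moves $k\ge1$ particles in one copy and $l\ge1$ in the other at a rate equal to the length of
$$(\Sigma^k_{\alpha,\beta},\Sigma^{k-1}_{\alpha,\beta}]\cap(\Sigma^l_{\alpha',\beta'},\Sigma^{l-1}_{\alpha',\beta'}].$$
That is, it matches jump sizes by quantile. In our model the jump size is nondecreasing in the mark size, so the coupling is realized by giving all copies the same marks.

Define heights by $\eta_t(x)=h_t(x-1)-h_t(x)$, where $h_0(0)=0$ and $h_t(x)-h_0(x)$ counts the particles that have crossed $(x,x+1)$. A mark of size $m$ on this bond acts by
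$$h(x)\mapsto\min\{h(x)+m,\ h(x-1),\ h(x+1)+K\}. \tag{10}$$

The next lemma is the discrepancy theorem of [GS] for this model, followed by the ordering argument of [Li] and [GS].

**Lemma 9.** Let the coupled pair $(\eta_t,\eta'_t)$ have a shift-invariant law. Then $\delta(t)=E|\eta_t(0)-\eta'_t(0)|$ is nonincreasing. If the law is also stationary, then almost surely $\eta\le\eta'$ or $\eta\ge\eta'$.

*Proof.* Put $e=h-h'$. By (10), after a mark on $(x,x+1)$ the new value of $e(x)$ lies in the convex hull of $e(x-1),e(x),e(x+1)$. So the mark cannot increase
$$|e(x-1)-e(x)|+|e(x)-e(x+1)|=\sum_{y=x}^{x+1}|\eta(y)-\eta'(y)|.$$
By shift invariance, $\delta(s)-\delta(t)$ is the mean total decrease caused by one bond during $(s,t]$. This proves the first claim. It also shows that in a stationary state no decrease ever occurs.

Suppose that, with positive probability, $\eta-\eta'$ has opposite signs at two given sites $x<y$. With positive probability, during one unit of time the two boundary bonds of $[x,y]$ receive no marks, while the inner bonds ring in enough successive sweeps to pack both configurations against $y$. Two packed configurations are ordered on $[x,y]$. So $\sum_{[x,y]}|\eta-\eta'|$ drops to $|\sum_{[x,y]}(\eta-\eta')|$, which is strictly smaller. This contradicts stationarity. ∎

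### 4.2 The path model

Let $V=\mathbb Z\times\mathbb R$. The cell at $(x,n)$ consists of the marks on $(x,x+1)$ during $(n,n+1]$. There are three kinds of steps:

- $(x,t)\to(x+1,t)$, with cost $0$;
- $(x,t)\to(x-1,t)$, with cost $K$;
- $(x,a)\to(x,b)$ for $n\le a<b\le n+1$, with cost equal to the total size of the marks on $(x,x+1)$ during $(a,b]$.

Hypothesis (H1) holds, with $b_y$ the total size of the marks in cell $y$. Under the coupling, for all initial states simultaneously,
$$h_t(x)=\min_y\{h_0(y)+T((y,0),(x,t))\}. \tag{11}$$

Indeed, the height increases along each step by at most its cost, which gives "$\le$". For equality, trace a path backward from $(x,t)$, and at each mark follow a term that attains the minimum in (10). This path stays between the two backward walks that move left, respectively right, at every mark they meet. Both are rate-$r$ Poisson walks. So the tracing reaches time 0. Moreover, for any $a>r$, the minimum is attained with $|y-x|\le at$ with probability tending to one.

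The subadditive ergodic theorem gives a convex homogeneous limit $g(z)=\lim n^{-1}T(0,[nz])$ on $\{t\ge0\}$. It satisfies $ET(0,(x,t))\ge g(x,t)$ for integer $x$ and real $t\ge0$. Put $g=\infty$ for $t<0$. Since $T$ is $K$-Lipschitz in the spatial coordinates of its endpoints,
$$\max_{|y|\le at}\bigl|T((y,0),(0,t))-g(-y,t)\bigr|=o(t)\quad\text{in probability}. \tag{12}$$

An optimal path from $0$ to $(x,t)$ costs at most $K|x|$ plus the marks on one bond up to time $t$. This is $O(|x|+t)$ with overwhelming probability. Each left step costs $K$, so the path can then be written with $O(|x|+t)$ steps. Thus (H2) holds with $\mathcal C=\{t>0\}$.

### 4.3 Strict concavity

Define
$$f(\rho)=\inf_{v\in\mathbb R}\{g(v,1)+\rho v\},\qquad0\le\rho\le K .$$
This function is concave. Since $g(v,1)\ge K\max(-v,0)$, it is nonnegative, and the infimum is attained when $0<\rho<K$.

We also have $f>0$ on $(0,K)$. To see this, replace $K$ and all mark sizes by 1, which can only lower $T(0,(0,t))$. By (11), the lowered value is the current through the origin for rate-$r$ TASEP started from the step configuration. By Rost's theorem [Ro] it is $rt/4+o(t)$, so $g(0,1)>0$. The function $g(\cdot,1)$ is nonincreasing and $K$-Lipschitz, so it has a subgradient $-\rho_0$ at $0$ with $\rho_0\in[0,K]$. Then $f(\rho_0)=g(0,1)>0$, and concavity gives the claim.

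**Lemma 10.** The function $f$ is strictly concave.

*Proof.* Suppose that $f$ is affine on an interval with interior point $\rho$. Let $v$ attain the infimum defining $f(\rho)$, and put $\xi=(v,1)$. The affine function $\rho'\mapsto g(\xi)+\rho'v$ lies above $f$ and touches it at $\rho$, so it equals $f$ on the interval. For every $\rho'$ in the interval, the functional
$$\ell_{\rho'}(x,t)=tf(\rho')-\rho'x$$
therefore belongs to $\partial g(\xi)$. Hence $\dim\partial g(\xi)=1$. This contradicts Theorem 3 once we verify (H3).

Let $X$ and $N$ be as in (H3). Let $\mathcal N$ be the number of marks in the $N$ cells, and put
$$\varepsilon=N^{-1/2},\qquad D=(1+\varepsilon)^{\mathcal N}e^{-\varepsilon rN}.$$
Then $ED=1$, and $ED^p=\exp\{rN((1+\varepsilon)^p-1-p\varepsilon)\}$ is bounded in $N$.

The quantity $E[XD]$ is the mean of $X$ when all rates are multiplied by $1+\varepsilon$. Multiplying the rates is the same as stretching time. Writing $z_s=(x,t)$, we get
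$$E[XD]\ge g(x,(1+\varepsilon)t)\ge\ell_\rho(z_s)+\varepsilon tf(\rho)\ge sg(\xi)+\frac{sf(\rho)}{\sqrt N}-C .$$
Subtracting $EX$ gives (H3) with $c=f(\rho)>0$. ∎

### 4.4 Existence, convergence and ergodicity

Let $j(\eta)=\sum_mr_m\min\{m,\eta(0),K-\eta(1)\}$ be the instantaneous current.

Take any shift-invariant initial law, and let $\varrho$ be its empirical density, which may be random. Then $h_0(y)=-\varrho y+o(|y|)$. By (11) and (12), for every $a>r$, the ratio $h_t(0)/t$ converges in probability to $\min_{|v|\le a}\{g(v,1)+\varrho v\}$. This limit cannot depend on $a$, so it equals $f(\varrho)$. Also $h_t(0)$ is at most $K$ times a Poisson variable of mean $rt$, which gives uniform integrability. Therefore
$$\frac1t\int_0^tEj(\eta_s)\,ds=\frac{Eh_t(0)}t\longrightarrow Ef(\varrho). \tag{13}$$

*Existence.* Let $\nu$ be shift-ergodic with density $\rho$. Let $\mu$ be any limit point of the time averages of the law of the process started from $\nu$. Then $\mu$ is stationary and shift-invariant, with $E_\mu\varrho=\rho$. Applying (13) to $\mu$ and to $\nu$ gives
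$$E_\mu f(\varrho)=E_\mu j=f(\rho).$$
By Lemma 10, $\varrho=\rho$ almost surely under $\mu$. Fix one law obtained in this way and call it $\mu_\rho$. Its mean current is $f(\rho)$.

*Convergence and uniqueness.* Let $\nu$ be any shift-ergodic law of density $\rho$, and start the coupled pair from $\nu\otimes\mu_\rho$. Take a limit point of its time-averaged laws. By Lemma 9, the two configurations are ordered under this limit. By the previous paragraph, both have empirical density $\rho$. So $|\eta-\eta'|$ has empirical density zero, and hence mean zero.

Since $\delta$ is nonincreasing, it follows that $\delta(t)\to0$. Thus the process started from $\nu$ converges in law to $\mu_\rho$. If $\nu$ is itself stationary, then $\nu=\mu_\rho$.

*Ergodicity.* Take $\nu$ to be an i.i.d. law. Then $\eta_t$ is a factor of an i.i.d. field, so it is shift-ergodic. For a local function $F$, let $A_nF$ be its average over $n$ consecutive shifts. Since $\eta'_t$ has law $\mu_\rho$,
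$$E_{\mu_\rho}\bigl|A_nF-E_{\mu_\rho}F\bigr|\le E\bigl|A_nF(\eta_t)-EF(\eta_t)\bigr|+C_F\,\delta(t).$$
Let $n\to\infty$ and then $t\to\infty$. This shows that $\mu_\rho$ is shift-ergodic. Together with Lemma 10, it completes the proof of Theorem 1. ∎

## 5. Proof of Theorem 2

Take $V=\mathbb Z^d$. In first-passage percolation, the cell at $y$ holds the weights of the $d$ edges $\{y,y+e_i\}$. In last-passage percolation, the step $y\to y+e_i$ costs $\tau_y=-\omega_y$, where $\omega_y$ is the vertex weight. Hypothesis (H1) is immediate in both cases.

To check (H3), let $D=N^{-1/2}\sum_e(\tau_e-E\tau)$, summed over all weights in the $N$ cells. Its moments are bounded uniformly in $N$. Let $\gamma^*$ be a self-avoiding minimizer for $X$. Let $X^e$ be the value of $X$ after replacing $\tau_e$ by an independent copy $\tau'_e$. By symmetry and the monotonicity of $X$,
$$\operatorname{Cov}(X,\tau_e)=E\bigl[(X-X^e)(\tau_e-\tau_e')^+\bigr]\ge E\bigl[\mathbf 1\{e\in\gamma^*\}\,\varphi(\tau_e)\bigr],$$
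where $\varphi(a)=E[((a-\tau)^+)^2]$. The function $\varphi$ is convex and nondecreasing, and it is positive above $\tau_*=\operatorname{ess\,inf}\tau$. Since $EX\ge g(z_s)\ge sg(\xi)-C$, hypothesis (H3) follows from
$$E\sum_{e\in\gamma^*}\varphi(\tau_e)\ge cs. \tag{14}$$

**First passage.** We use Kesten's estimate [Ke, Proposition 5.8]. Suppose nonnegative i.i.d. edge weights vanish with probability less than $p_c$. Then there is $a>0$ such that, outside an event of probability exponentially small in $n$, every self-avoiding path from $0$ with at least $n$ edges has weight at least $an$.

Applied to $\tau$, this shows that geodesics from $0$ to $z$ have $O(|z|)$ edges with overwhelming probability. So (H2) holds, with $g$ the time-constant norm and $\mathcal C=\mathbb R^d\setminus\{0\}$.

Next choose $\delta>0$ with $P(\tau\le\tau_*+\delta)<p_c$, and apply the estimate to the weights $\mathbf 1\{\tau_e>\tau_*+\delta\}$. With high probability, $\gamma^*$ has at least $c's$ edges of weight above $\tau_*+\delta$. This proves (14).

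The normal cone of the limit shape $\{g\le1\}$ at a boundary point $\xi$ is generated by $\partial g(\xi)$. By Theorem 3 it has dimension at most $d-1$, so it has Lebesgue measure zero. Every linear functional attains its maximum over the shape at an extreme point, so the normal cones at extreme points cover $\mathbb R^d$. Hence there are uncountably many extreme points.

**Last passage.** The shape function is finite and concave on the closed orthant [Ma]. Let $g$ be its negative there, and $+\infty$ elsewhere. Every path from $0$ to $z$ has exactly $|z|_1$ steps, so (H2) holds with $\mathcal C=(0,\infty)^d$.

We claim that $g(\xi)>\tau_*|\xi|_1$. This is trivial if $\tau_*=-\infty$. Otherwise choose $\delta>0$ so that $p=P(\tau\le\tau_*+\delta)$ satisfies $2d\sqrt p<1$. Outside an event of probability at most $(2d\sqrt p)^n$, every $n$-step path from $0$ has at least $n/2$ costs above $\tau_*+\delta$. This proves the claim.

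With $n=|z_s|_1$, Jensen's inequality now gives
$$E\sum_{e\in\gamma^*}\varphi(\tau_e)\ge n\varphi(EX/n)\ge n\varphi(g(z_s)/n)\ge cs .$$
So (14) holds, and Theorem 3 applies. ∎
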